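\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,cite}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bI}{{\mathbb I}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bW}{{\mathbb W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\rd}{{\rm d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
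\numberwithin{equation}{section}

\begin{document}

\title[The coarsening rate of the Mullins-Sekerka flow]{The coarsening rate of the Mullins-Sekerka flow with random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the planar Mullins-Sekerka flow starting from a dilute collection of $N$ discs with independent random radii coarsens at the rate $t^{1/3}$, up to logarithmic factors.
The bounds are two-sided and pointwise in time, and they cover the whole evolution from $N$ particles to a single one.
They hold for the full free boundary problem, in which the particles move, deform, and vanish.
The proof represents the flow by potentials and controls its Jacobian through all extinctions.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

The Mullins-Sekerka problem describes two phases which exchange mass by diffusion, so that their areas stay constant while the interface between them shortens.
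Its short-time theory is well developed.
Classical solutions in a bounded container were constructed in \cite{CHY96,ES98}.
Escher, Matioc, and Matioc \cite{EMM} used layer potentials to solve the problem in the whole plane for graphs of almost critical regularity.
The final approach to equilibrium is studied in \cite{COW19,SWW25} for a flat interface and in \cite{JMPS} for weak solutions on the torus.

Between these two regimes lies Ostwald ripening, one of the main applications of the model: small particles dissolve and feed the large ones.
Lifshitz and Slyozov \cite{LS61} and Wagner \cite{Wa61} predicted that the typical radius grows like $t^{1/3}$.
Kohn and Otto \cite{KO02} proved one half of this law for the Cahn-Hilliard equation, namely that coarsening cannot be faster in a time-averaged sense.
Versions for small volume fraction and for mean-field models are given in \cite{CNO06,DP05}.
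The other half cannot hold for all data, because any union of equal discs is stationary.
One has to show that typical solutions do not stay long near these equilibria.
To our knowledge, lower bounds on the coarsening rate have been published only for reduced models.
Conlon \cite{Co11} treats the mean-field equation, and Eichenberg \cite{Ei18} constructs special solutions of a lattice model for which the question of generic behavior is raised in \cite{HNV16}.
The rigorous derivations of reduced models \cite{Ni99,NO01a,NO01b,AF03,AFK04} concern bounded intervals of rescaled time or a fixed number of particles, and they do not yield a growth law.

In this paper we prove both halves of the law, up to logarithms, for the free boundary problem itself.
Let $\Omega^-(t)\subset\R^2$ be a bounded set with boundary $\G(t)$ and exterior $\Omega^+(t)$.
We write $\nu$ for the outward normal, $V$ for the normal velocity, and $\kappa$ for the curvature, which is positive for a disc.
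The evolution is governed by
\begin{subequations}\label{PB}
\begin{equation}\label{PB1}
\left.
\arraycolsep=1.4pt
\begin{array}{rcll}
\Delta U^\pm&=&0&\quad\text{in $\Omega^\pm(t)$,}\\[1ex]
U^\pm&=&\kappa&\quad\text{on $\G(t)$,}\\[1ex]
\sup|U^+|&<&\infty,&\\[1ex]
V&=&\p_\nu U^+-\p_\nu U^-&\quad\text{on $\G(t)$,}
\end{array}
\right\}
\end{equation}
and it starts from $N$ small discs,
\begin{equation}\label{IC}
\Omega^-(0)=\bigcup_{j=1}^N B(x_j^0,\e\xi_j),\qquad \xi_j\in[1,2].
\end{equation}
\end{subequations}
We call the components of $\Omega^-(t)$ particles and denote their number by $n(t)$.
A solution is understood to be smooth except at finitely many \emph{extinction times}.
At each of these, one particle shrinks to a point and the others converge smoothly.
Such solutions are unique, see Lemma~\ref{L:A2}.

If $\G(t)$ solves \eqref{PB1}, then so does $\mu^{-1}\G(\mu^3t)$ for $\mu>0$, which explains the exponent $1/3$.
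Since capacity in the plane is logarithmic, the natural time variable is
\[
\hat t:=\frac{t}{\e^3\lambda},\qquad \lambda:=\log(1/\e).
\]
The total area is conserved, so $(N/n(t))^{1/2}$ is the factor by which the root mean square radius has grown.
The length $|\G(t)|$ of the interface is the energy of the system.
Our main result determines the behavior of both quantities.

\begin{thm}\label{MT1}
There is an absolute constant $p$ with the following property.
Let $\xi_1,\xi_2,\ldots$ be independent random variables with a common density of bounded variation supported in $[1,2]$, and let $\vartheta\in(0,1)$.
Then there are $C,\e_0>0$, depending only on this density and on $\vartheta$, such that for
\[
0<\e\le\e_0,\qquad 1\le n_0<N\le\e^{-1/p},\qquad \e^{1/p}\le|x_j^0-x_k^0|\le1\quad\text{for $j\ne k$},
\]
the following holds with probability at least $1-\vartheta^{n_0}$.
\begin{itemize}
\item[(i)] The solution to \eqref{PB} exists up to a finite time $T$ at which only $n_0$ particles are left.
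\item[(ii)] For all $t<T$ with $\hat t\ge2$,
\begin{equation}\label{law}
\frac1C\Big(\frac{\hat t}{\log\hat t}\Big)^{1/3}\le\Big(\frac N{n(t)}\Big)^{1/2}\le C\,\frac{|\G(0)|}{|\G(t)|}\le C^2\,\hat t^{\,1/3}(\log\hat t\,)^{1/6}.
\end{equation}
\end{itemize}
\end{thm}

The constants do not depend on $N$, on $\e$, or on the centers, which are arbitrary apart from being separated.
For $n_0=1$ the theorem covers the complete ripening process.
If $N$ is of order $\e^{-1/p}$, the radii grow during this process by a fixed power of the inverse volume fraction.
Such a system is far from the mean-field regime, since a screening region contains only about $\lambda\approx\log N$ particles, cf.~\cite{NO01b}.
We do not remove the logarithms in \eqref{law}, and we do not treat the limit $N\to\infty$ at a fixed volume fraction.

The proof rests on the instability of configurations with many small particles.
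While such a configuration persists, the flow expands volume in the space of areas at a rate which we identify explicitly.
Persistence is therefore unlikely, unless the earlier evolution has concentrated the law of the surviving areas on a very small set.
This is excluded in Section~\ref{Sec:3.4} by a monotonicity property of the expansion rate.

The main difficulty is to carry this out for \eqref{PB}.
The instability amplifies errors exponentially, so approximating the areas by a finite system of differential equations gives no information on probabilities.
We therefore estimate the Jacobian of the exact flow.
In Section~\ref{Sec:2} we use single layer potentials, in the spirit of \cite{EMM}, to split \eqref{PB} into equations for the areas and for the shapes.
The shapes are measured in analytic norms whose weight cancels the morphological instability of a growing particle.
In Sections~\ref{Sec:3.1}--\ref{Sec:3.3} we construct the flow through the extinctions, show that the present areas and the past extinction times determine the solution in a Lipschitz manner, and derive a Liouville inequality.
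The theorem is proven in Section~\ref{Sec:3.5}.

Three ingredients are borrowed.
Particle systems of this kind become parabolic when time is reversed, a fact exploited in \cite{Ei18}.
Spaces of analytic functions were used for nearly circular Hele-Shaw interfaces in \cite{CP93}.
The last inequality in \eqref{law} is deduced from the first by the energy-dissipation argument of \cite{KO02,DP05}.

\subsection{Notation}\label{Sec:1.1}
We set $M:=\e^{-1/p}$ and $\delta:=\e^{1/4}$, and $\e$ is always sufficiently small.
We write $X\preceq Y$ if $X\le M^{\mathsf c}Y$ with an absolute exponent $\mathsf c$, and $X=O(Y)$ if $|X|\preceq Y$.
In particular $N\preceq1$ and $\lambda\preceq1$.
Only finitely many exponents $\mathsf c$ occur and none depends on $p$.
We fix $p$ so large that every term $O(\e^{1/20})$ below tends to zero as $\e\to0$.
The letters $C,c$ denote positive constants which depend only on the law of $\xi_1$, and in Step~2 of Section~\ref{Sec:3.5} also on $\vartheta$.

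The set of particles present is $S\subset\{1,\ldots,N\}$, and $|\cdot|$ is the $\ell^1$-norm on $\R^S$.
The $j$th particle has area $2\pi a_j$, and
\[
R_j:=\sqrt{2a_j},\quad u_j:=1/R_j,\quad L_j:=\log(1/R_j),\quad m:=\min_{j\in S}R_j,\quad L:=\log(1/m).
\]
The vector $a$ ranges over $\cO_S:=\{a\,:\,0<R_j\le M\e\text{ for $j\in S$}\}$.
Finally, $\p_j:=\p/\p a_j$ and $\one:=(1,\ldots,1)^\top$.

\section{A formulation by potentials}\label{Sec:2}

We first study an electrical network which describes the exchange of mass to leading order.
We then write \eqref{PB} as an evolution problem for areas and shapes and compare it with this network.

\subsection{A network of conductors}\label{Sec:2.1}
For a square matrix $H$, let $\cA[H]$ be the upper left block of the inverse of the bordered matrix $\left(\begin{smallmatrix}H&\one\\ \one^\top&0\end{smallmatrix}\right)$.
Thus $\alpha=\cA[H]\phi$ is the vector with zero sum such that $H\alpha-\phi\in\R\one$.
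Whenever both sides exist,
\begin{equation}\label{resolvent}
\cA[H+E]-\cA[H]=-\cA[H]E\cA[H+E]=-\cA[H+E]E\cA[H].
\end{equation}

\begin{lemma}\label{L:net}
There is a symmetric matrix $G$, with $G_{jj}=O(\delta^2)$ and $G_{jk}=-\log|x_j^0-x_k^0|+O(\delta^2)$ for $j\neq k$, such that the following holds for all $S$ and $a\in\cO_S$.
The matrix $H:=(G_{jk})_{j,k\in S}+\diag(L_j)$ is positive definite on vectors with zero sum, and $A:=\cA[H]$ satisfies, for $j\ne k$ and $\phi\in\R^S$,
\begin{equation}\label{net}
A\one=0,\qquad A_{jk}\le0,\qquad A_{jj}\le\frac3{L_j},\qquad \langle\phi,A\phi\rangle\ge\frac{(\phi_j-\phi_k)^2}{L_j+L_k+1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $H^1$ be the $N\times N$ matrix with entries $-\log|x_j^0-x_k^0|$ off the diagonal and $\log\delta^{-2}$ on it.
A signed measure of total mass zero has nonnegative logarithmic energy.
We apply this to uniform measures on the circles $|z-x^0_j|=1/(2M)$ and get $\sum\alpha_j^2\le\langle\alpha,H^1\alpha\rangle\preceq\sum\alpha_j^2$ whenever $\sum\alpha_j=0$.

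Let $\alpha:=\cA[H^1]e_k$ and
\[
\Phi(z):=\Phi_\infty-\sum_j\alpha_j\log\max\{|z-x_j^0|,\delta^2\},
\]
with $\Phi_\infty$ chosen so that $\Phi(x_j^0)=\delta_{jk}$.
Then $\Phi=\delta_{jk}+O(\delta^2)$ on $B(x_j^0,\delta^2)$, and $\Phi$ is bounded and harmonic outside these discs.
Hence $-\Phi\preceq\delta^2$ everywhere.
For $j\neq k$ the mean of $\Phi$ over the circle $|z-x_j^0|=e\delta^2$ is $-\alpha_j$, so $\alpha_j\preceq\delta^2$.
Consequently $A^2:=\cA[H^1]+M^{\mathsf c}\delta^2(NI-\one\one^\top)$ has negative off-diagonal entries for a suitable $\mathsf c$.
We have $A^2=\cA[H^2]$ with a symmetric matrix $H^2=H^1+O(\delta^2)$ which is positive definite on vectors with zero sum.

We set $G:=H^2-(\log\delta^{-2})I$.
Then $H$ is the restriction of $H^2$ to $S$ plus $\diag(d_j)$, where $d_j:=\log(\delta^2/R_j)\ge L_j/3$.
Now let $\alpha:=Ae_k$, extended by zero outside $S$.
There is $\psi\in H^2\alpha+\R\one$ with $\psi_j+d_j\alpha_j=\delta_{jk}$ for $j\in S$.
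Since $A^2\psi=\alpha$, we find $(A^2+\diag(1_{j\in S}/d_j))\psi=e_k/d_k$.
This matrix is positive definite with nonpositive off-diagonal entries, so its inverse is nonnegative.
Thus $\psi\ge0$, and $A_{jk}=-\psi_j/d_j\le0$ for $j\ne k$.
Moreover $A_{kk}=\langle\alpha,H\alpha\rangle\ge d_kA_{kk}^2$.
The last bound in \eqref{net} follows from $\phi_j-\phi_k=\langle A\phi,H(e_j-e_k)\rangle$ and the Cauchy-Schwarz inequality.
\end{proof}

In particular $|A_{jk}|\le\min\{A_{jj},A_{kk}\}$, and $A_{jj}\ge1/(3L_j)$ if some other particle is at least as large as the $j$th.
Let $-\Delta_S$ be the determinant of the bordered matrix associated with $H$.
We define a weight, an expansion rate, and for $r\ge0$ a vector field on $\cO_S$ by
\[
w=w_S:=\Delta_S\prod_{j\in S}R_j,\qquad \cD:=\sum_{j\ne k}|A_{jk}|u_j^2u_k,\qquad F^r_j:=-(Au)_j-ru_j\sum_{k\ne j}|A_{jk}|u_k.
\]

\begin{lemma}\label{L:D}
Let $|S|\ge2$.
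\begin{itemize}
\item[(i)] The derivative of $F^0$ is $A\diag(\beta_k)$, where $\beta_k:=u_k^2(u_k+F^0_k)$ and $u_k^3/2\le\beta_k\preceq u_k^2/m$.
\item[(ii)] We have $\p_j\log w=u_j^2(1-A_{jj})$, $\ w_SA_{jj}u_j=w_{S\setminus\{j\}}$, and
\begin{equation}\label{wbound}
3^{-|S|}\prod_{j\in S}R_jL_j\le w_S\min_{j\in S}L_j\le3^{|S|}\prod_{j\in S}R_jL_j.
\end{equation}
\item[(iii)] The function $\cD$ is nonincreasing in each variable, and $|\nabla\cD|\preceq m^{-5}$.
\item[(iv)] For every $r\geq0$ we have $\dv(wF^r)=w\cD$. If $R_j=r$, then $w_SF_j^r=-w_{S\setminus\{j\}}$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\p_iu_i=-u_i^3$ and $\p_iH_{ii}=-u_i^2$, so \eqref{resolvent} gives $\p_iA_{jk}=u_i^2A_{ji}A_{ik}$.
This proves (i), since $F_k^0\ge-A_{kk}u_k$.
Cramer's rule yields $\p_j\log\Delta_S=-u_j^2A_{jj}$ and $A_{jj}=\Delta_{S\setminus\{j\}}/\Delta_S$, while $\Delta_{\{j\}}=1$.
Removing the particles in increasing order of size, we obtain (ii).

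If $i\notin\{j,k\}$, then $\p_i|A_{jk}|\le0$.
If $i\in\{j,k\}$, then $\p_i|A_{jk}|=u_i^2A_{ii}|A_{jk}|$, so $|A_{jk}|u_i$ is nonincreasing in $a_i$.
This proves (iii).
Finally, (i) and (ii) give
\[
w^{-1}\dv(wF^0)=\sum_ju_j^2(A_{jj}u_j+F_j^0)=\cD,
\]
and $wu_jA_{jk}$ does not depend on $a_j$.
If $R_j=r$, then $F^r_j=-A_{jj}u_j$. Hence (iv) holds.
\end{proof}

By (i), the difference $F^0(a)-F^0(b)$ equals $Q(a-b)$, where $Q$ has nonpositive off-diagonal entries and zero column sums.
For such matrices, $\dot\alpha=Q(t)\alpha+e$ implies for $t'<t$ that
\begin{equation}\label{contr}
|\alpha^+(t')|\le|\alpha^+(t)|+\int_{t'}^t|e^-|\,\rd t'',\qquad |\alpha(t')|\le|\alpha(t)|+\int_{t'}^t|e|\,\rd t'',
\end{equation}
where $\pm$ denotes positive and negative parts.

\subsection{Some integral operators}\label{Sec:2.2}
Let $\bW_k$ be the space of sequences $f=(f_l)_{l\in\mathbb Z}$ with norm $|f|_k:=\sum(1+|l|)^k|f_l|$.
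On the $j$th particle we identify $f$ with the function
\[
\theta\mapsto\sum_lf_l\,s_j^{|l|}e^{il\theta},\qquad s_j:=R_j/\delta^2.
\]
Products, derivatives, and real parts refer to these functions.
The mean of $f$ is $f_0$.
Let $|D|$ be the multiplier with symbol $|l|$, let $f^\perp$ be the part of $f$ with $|l|\ge2$, and set $\cL:=2|D|(|D|^2-1)$.
Then $\frac49|f^\perp|_{k+3}\le|\cL f|_k\le2|f^\perp|_{k+3}$.
The sequence $\mathbf e$ with the single nonzero entry $\mathbf e_1=1$ represents $s_je^{i\theta}$.

We identify $\R^2$ with $\mathbb C$ and parametrize the boundary of the $j$th particle by
\[
z_j(\theta)=x_j+R_je^{i\theta}\varrho_j(\theta)=x_j+\delta^2\mathbf e\varrho_j,\qquad \varrho_j:=(1+2h_j)^{1/2},
\]
where $h_j=h_j^\perp$ is real.
The enclosed area is then $2\pi a_j$.
The curvature is $u_j\mathsf k(h_j)$, with $\mathsf k(h)$ the curvature of $e^{i\theta}(1+2h)^{1/2}$.
Position and shape are encoded in the single sequence
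\[
\omega_j:=R_j^2h_j+\delta^2\re\big(\overline{(x_j-x_j^0)}\,\mathbf e\big).
\]
We call $(a,\omega)$ \emph{admissible} if $|S|\geq2$, $a\in\cO_S$, $|h_j|_3\le\delta$, and $|x_j-x_j^0|\le\delta^2$ for $j\in S$.
For fixed $S$ these conditions define a convex set of pairs $(a,\omega)$.

Let $v_j:=V|\p_\theta z_j|=\im(\overline{\p_tz_j}\,\p_\theta z_j)$, whose mean is $\dot a_j$.
Taking into account that $s_j$ depends on time, we compute
\begin{equation}\label{kin}
v_j-\dot a_j=(1+\bT_j)\dot\omega_j+\dot a_j|D|h_j,\qquad \bT_j\dot\omega_j:=\delta^2\p_\theta\im\big(\overline{\dot x_j}\,\mathbf e(\varrho_j-1)\big).
\end{equation}
Here $\dot\omega_j$ is the derivative of the sequence, and $\bT_j$ involves only the entries with $l=\pm1$.

By the jump relations, \eqref{PB1} holds if and only if $\sum\dot a_j=0$ and, for some constant $\bar u$, the potential
\[
U(z)=\bar u+\frac1{2\pi}\sum_k\int_0^{2\pi}\log|z-z_k(\theta')|\,v_k(\theta')\,\rd\theta'
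\]
equals $\kappa$ on $\G$.
We split off the main parts of the kernel and set $(\bB v)_j:=\bK(h_j)v_j+\sum_{k\ne j}\bI_{jk}v_k$, where
\begin{align*}
\bK(h_j)v(\theta)&:=\frac1{2\pi}\int_0^{2\pi}\log\Big|\frac{e^{i\theta}\varrho_j(\theta)-e^{i\theta'}\varrho_j(\theta')}{e^{i\theta}-e^{i\theta'}}\Big|v(\theta')\,\rd\theta',\\
\bI_{jk}v(\theta)&:=\frac1{2\pi}\int_0^{2\pi}\log\Big|\frac{z_j(\theta)-z_k(\theta')}{x_j-x_k}\Big|v(\theta')\,\rd\theta'.
\end{align*}
The kernel $\frac1{2\pi}\log|e^{i\theta}-e^{i\theta'}|$ annihilates constants and has the symbol $-1/(2|l|)$ for $l\neq0$.
Therefore $U=\kappa$ on $\G$ is equivalent to the two equations
\begin{align}
v_j-\dot a_j&=2|D|\big((\bB v)_j-u_j\mathsf k(h_j)\big),\label{osc}\\[1ex]
L_j\dot a_j-\sum_{k\ne j}\dot a_k\log|x_j-x_k|+u_j-\bar u&=\big((\bB v)_j+u_j(1-\mathsf k(h_j))\big)_0.\label{mean}
\end{align}
The mapping properties of $\bK$, $\bI_{jk}$, $\bT_j$, and $\mathsf k$ are collected in Lemma~\ref{L:A1}.

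\subsection{The evolution problem}\label{Sec:2.3}
In the next result, $d$ denotes the derivative with respect to $(a,\omega)$ in a direction $(\alpha,\eta)$, and $|\eta|_0:=\sum_j|\eta_j|_0$.

\begin{prop}\label{P:1}
For admissible states, \eqref{PB1} is equivalent to a system
\begin{equation}\label{EP}
\dot a=F(a,\omega),\qquad \dot\omega_j=-u_j^3\cL\omega_j+\cN_j(a,\omega),\quad j\in S.
\end{equation}
There is a matrix $\hat A=\hat A(a,\omega)$ such that
\begin{align}
&\hat A_{jk}=A_{jk}+O(\delta^2A_{jj}A_{kk}),\qquad F_j=-(\hat Au)_j+O(A_{jj}),\label{F1}\\[1ex]
&dF=\hat A\diag\big(u_k^2(u_k+F_k)\big)\alpha+O\Big(\frac{|\alpha|+|\eta|_0}{\e m}\Big),\label{F2}\\[1ex]
&|\cN_j|_0\preceq\frac{\delta^2}m,\qquad |\cN_j|_3\preceq\delta u_j|h_j|_6+\frac{\delta^2+\delta|h_j|_4}m,\label{N1}\\[1ex]
&|d\cN_j|_0\preceq\frac{|\eta|_0}{\e m}+\sum_k\Big(\frac{u_k^2}m|\alpha_k|+\delta u_k^3|\eta_k^\perp|_3+\delta\frac{u_k^2}m|\eta_k^\perp|_1\Big).\label{N2}
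\end{align}
In particular,
\begin{equation}\label{F3}
|F|\preceq\frac1{mL}\qquad\text{and}\qquad|F-F^0|\preceq\frac{\delta^2}{mL}.
\end{equation}
\end{prop}
\begin{proof}
\noindent{\em Step 1.}
We regard $s_i^2$, $h_i$, and the two components of $x_i$ as independent complex variables in the domain
\begin{equation}\label{dom}
|s_i^2|<1,\qquad|h_i|_1<2\delta,\qquad|x_i-x_i^0|<\delta,\qquad i\in S.
\end{equation}
By Lemma~\ref{L:A1}, the operator $|D|\bB$ has norm $O(\delta)$ on $\bW_0^S$.
A Neumann series thus solves \eqref{osc} for $v$ as a linear function of $(\dot a,u)$.
The coefficient of $\dot a_k$ in $v_j-\dot a_j$ is holomorphic on \eqref{dom}, and that of $u_k$ is holomorphic on the part of \eqref{dom} where $|h_k|_3<2\delta$.
Both are $O(\delta)$ in $\bW_0$.\medskip

\noindent{\em Step 2.}
The right side of \eqref{mean} now has the form $(J^1\dot a+Ju)_j$, with holomorphic matrices $J^1,J=O(\delta)$.
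Suppose that $s_j=0$.
By the last part of Lemma~\ref{L:A1}, the equations \eqref{osc} for the other particles and the right sides of all equations \eqref{mean} involve neither $h_j$ nor $u_j$.
So $J^1$ and $J$ are independent of $h_j$, and the $j$th column of $J$ vanishes.
If all $s_i$ are zero, then $J^1=0$ as well.
At admissible states, the Schwarz lemma in $s_j^2=2a_j/\e$ and Cauchy's estimates therefore give
\[
J^1=O(\e),\qquad J_{kj}=O(R_j^2/\e),
\]
and the derivatives of $J^1$ and $J$ with respect to $s_j^2$, $x_j$, and $h_j\in\bW_3$ are $O(1)$, $O(1)$, and $O(s_j^2)$, respectively.

The two matrices depend only on the curves.
They do not change if we use $2s_j$ instead of $s_j$ to identify sequences with functions, and all estimates remain valid for that choice.
The change multiplies the $l$th entry of $h_j$ by $2^{-|l|}$.
Hence the last derivative bound holds with $\bW_0$ in place of $\bW_3$.
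Since $h_j=\omega_j^\perp/(2a_j)$, we conclude that $dJ^1$ and $dJ$ are $O((|\alpha|+|\eta|_0)/\e)$.

Thus \eqref{mean} reads $(H+E)\dot a=\bar u\one-u+Ju$, where $E=O(\delta^2)$, $Ju=O(1)$, and $dE=O((|\alpha|+|\eta|_0)/\e)$.
We obtain $F=-\hat A(u-Ju)$ with $\hat A:=\cA[H+E]=O(1)$.
By \eqref{resolvent} we have $\hat A-A=-AEA+AE\hat AEA$, which gives \eqref{F1}.
Since $A_{kk}u_k\le3/(mL)$ and $mL\preceq\e$, also \eqref{F3} follows.
Differentiation yields
\[
dF=-\hat A\big((dH+dE)F+du-d(Ju)\big),
\]
and this proves \eqref{F2}.\medskip

\noindent{\em Step 3.}
By Lemma~\ref{L:A1}, the terms of \eqref{osc} which are not $O(\delta^2)(|\dot a|+|u|)$ are $-u_j\cL h_j$ and $\dot a_j|D|h_j$.
The second of these cancels against the last term in \eqref{kin}.
As $\bT_j\cL h_j=0$, we arrive at \eqref{EP} with
\[
\cN_j=\sum_k(P_{jk}u_k+P'_{jk}F_k).
\]
The sequences $P_{jk}$ and $P'_{jk}$ are $O(\delta^2)$ in $\bW_0$ and holomorphic on the domains found in Step~1.
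This gives the first bound in \eqref{N1}.
The second follows when we insert $|v_k-\dot a_k|_0\preceq\delta/m$ into the right side of \eqref{osc} and use Lemma~\ref{L:A1} with $k=4$.
Finally, Cauchy's estimates show that
\[
|dP_{jk}|_0+|dP'_{jk}|_0\preceq\delta\sum_i\big(|ds_i^2|+|dh_i|_1+|dx_i|\big)+\delta|dh_k|_3,
\]
where the last term is needed only for $P_{jk}$.
Together with $dh_i=u_i^2(\eta_i^\perp-2\alpha_ih_i)$ and \eqref{F2}, this proves \eqref{N2}.
\end{proof}

\section{The flow of probability and the proof of the main result}\label{Sec:3}

In Sections~\ref{Sec:3.1} and~\ref{Sec:3.2} we prove deterministic estimates for \eqref{EP}.
They lead to a volume inequality in Section~\ref{Sec:3.3}, which is combined with the monotonicity of $\cD$ in Section~\ref{Sec:3.4}.
All solutions start from \eqref{IC} with the same centers, so $\omega(0)=0$ and $a(0)\in[\e^2/2,2\e^2]^N$.

\subsection{The flow through extinctions}\label{Sec:3.1}
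We introduce two very small radii and a rate,
\[
r_*:=e^{-M^2},\qquad\sigma:=r_*^2,\qquad\gamma:=m^{-2}\max\{m,\sigma\}^{-1}.
\]
A particle is called \emph{dying} if $R_j<\sigma$.
We will use repeatedly that
\begin{equation}\label{gam}
\frac1{\e m}+\frac1{m^2}\preceq\e\gamma,\qquad\text{and}\qquad \frac{u_k^2}m\le\Big(\frac{u_k}m\Big)^{3/2}\le\frac{u_k}{m^2}\le\gamma\quad\text{if $R_k\ge\sigma$}.
\end{equation}
We stop a solution at the first time $T^*$ at which one of the following happens: $t=M^2\e^3$; only one particle is left; or two particles, both present just before this time, have limiting radii at most $r_*$.
The third case is called a \emph{cluster}.

\begin{prop}\label{P:ex}
The solution exists and is admissible on $[0,T^*)$.
The radius of a dying particle is decreasing.
Moreover,
\begin{equation}\label{occ}
\cJ(\rho):=\int_{\{t<T^*,\ m\le\rho\}}\frac{\rd t}{m^2L}\preceq\rho\qquad\text{for all $\rho>0$},
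\end{equation}
and consequently
\begin{equation}\label{ints}
\int_0^{T^*}\frac{\rd t}m\preceq\e^2,\qquad\int_0^{T^*}L^2\gamma\,\rd t\preceq1,\qquad|\{t<T^*\,:\,m\le\e^2\}|\preceq\e^6.
\end{equation}
\end{prop}
\begin{proof}
We derive the estimates on an arbitrary compact subinterval of $[0,T^*)$ on which an admissible solution exists.
Conservation of area gives $N\e^2\le\sum R_j^2\le4N\e^2$, so the largest radius lies in $[\e,M\e/2]$.\medskip

\noindent{\em Step 1.}
If the $j$th particle is dying, all other radii exceed $r_*$, and \eqref{F1} gives
\begin{equation}\label{dying}
F_j=-A_{jj}u_j\big(1+O(\delta^2A_{jj}+R_j/r_*)\big),\qquad\frac1{3L_j}\le A_{jj}\le\frac3{L_j}.
\end{equation}
Hence $-\dot R_j$ is comparable to $1/(R_j^2L_j)$.
In particular $R_j$ decreases and $\cJ$ is finite.\medskip

\noindent{\em Step 2.}
Let $\rho\le\e/2$ and $\phi_j:=(u_j-1/(2\rho))^+$.
Let $\varphi(a_j)$ be the primitive of $\phi_j$ with $\varphi(0)=0$, so that $0\le\varphi\le2\rho$.
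The largest particle has $\phi_j=0$.
Therefore \eqref{net} yields
\[
\langle\phi,Au\rangle=\sum_{j<k}|A_{jk}|(\phi_j-\phi_k)(u_j-u_k)\ge\langle\phi,A\phi\rangle\ge\frac{(\max\phi_j)^2}{3L}.
\]
With \eqref{F3} we obtain
\[
\frac{\rd}{\rd t}\sum_j\varphi(a_j)\le\frac1{m^2L}\Big(-\frac1{12}1_{\{m\le\rho\}}+O(\delta^2)1_{\{m\le2\rho\}}\Big).
\]
It follows that $\cJ(\rho)\le24N\rho+\cJ(2\rho)/4$.
Since also $\cJ(\infty)\le\cJ(\e/2)+4M^2\e$, we get \eqref{occ}, first for $\rho\ge\e/2$ and then by iteration for all $\rho$.
Summation over dyadic values of $m$ gives \eqref{ints}, because $\log(1/\sigma)\preceq1$.\medskip

\noindent{\em Step 3.}
We have $|h_j|_3=u_j^2|\omega_j^\perp|_3$, so \eqref{EP} implies
\[
\frac{\rd}{\rd t}|h_j|_3\le-\frac49u_j^3|h_j|_6+u_j^2|\cN_j|_3-2u_j^2F_j|h_j|_3.
\]
Here $-F_j\le3u_j/L_j+O(\delta^2/m)$.
We insert \eqref{N1}, use $|h_j|_4\le|h_j|_3^{2/3}|h_j|_6^{1/3}$ and Young's inequality, and find
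\begin{equation}\label{shape}
\frac{\rd}{\rd t}|h_j|_3\le-\frac14u_j^3|h_j|_6+O\big(\delta^2(u_j/m)^{3/2}\big).
\end{equation}
Before the particle is dying, the source term is $O(\delta^2\gamma)$ and its integral is $O(\delta^2)$.
Afterwards it is $O(\delta^2u_j^3)$ and is balanced by the damping.
Hence $|h_j|_3\preceq\delta^2$ at all times.
By \eqref{N1} we also have $|\dot x_j|\preceq1/m$, so $|x_j-x_j^0|\preceq\e^2$.\medskip

\noindent{\em Step 4.}
These bounds are much stronger than admissibility.
By Lemma~\ref{L:A2} the solution can thus be continued as long as $m$ stays positive.
The derivatives $\dot a$ and $\dot\omega_j\in\bW_0$ are $O(1/m)$ and hence integrable.
So the state has a limit when $m\to0$, and the bound in $\bW_3$ passes to this limit.
If no cluster occurs, exactly one particle vanishes.
The others converge smoothly because $s_j<1/2$, and we restart the flow with them.
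\end{proof}

\subsection{The backward stability property}\label{Sec:3.2}
Forward in time, the areas are strongly unstable.
Backward in time they are stable, provided that the extinction times are kept fixed.

\begin{prop}\label{P:back}
Let $(a,\omega)$ and $(\tilde a,\tilde\omega)$ be two solutions which have not been stopped by time $t$.
Assume that in both of them the same particles vanish at the same times in $[0,t]$, and that $|a(t)-\tilde a(t)|\le\sigma^2/4$.
Then
\[
\sup_{[0,t]}|a-\tilde a|\le2|a(t)-\tilde a(t)|\qquad\text{and}\qquad|\omega(t)-\tilde\omega(t)|_0\preceq L(t)\,|a(t)-\tilde a(t)|,
\]
where $L$ is formed with the smallest radius occurring in either solution.
\end{prop}
\begin{proof}
In this proof $m$, $L$, and $\gamma$ refer to that smallest radius; the bounds \eqref{ints} remain valid.
We set
\[
\alpha:=a-\tilde a,\qquad\eta:=\omega-\tilde\omega,\qquad X:=\sup_{[0,t]}|\alpha|,\qquad Z:=\sup_{[0,t]}\frac{|\eta|_0}L.
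\]

\noindent{\em Step 1.}
Let $I_k$ be the set of times in $[0,t]$ at which the $k$th particle is dying in at least one solution.
It is an interval which ends at $t$ or at the extinction of this particle.
We claim that the $I_k$ are disjoint.
Otherwise $R_j<\sigma$ and $\tilde R_k<\sigma$ at some time, with $j\ne k$.
Both inequalities persist while the particles exist.
If one of the two vanishes by time $t$, it does so in both solutions, and one solution has a cluster.
If neither does, then $R_j(t)<\sigma$ and $R_k(t)<2\sigma$, which is again a cluster.

Hence $m=\min\{R_k,\tilde R_k\}$ on $I_k$, and $L$ is increasing there.
By \eqref{dying}, the radii $R_k$ and $\tilde R_k$ are comparable near their common extinction time, so $L|\alpha_k|\to0$ at that time.\medskip

\noindent{\em Step 2.}
We integrate the estimates of Proposition~\ref{P:1} along the segment joining the two states.
This segment consists of admissible states with at most one radius below $\sigma$.
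Let $Q$ be the average of $A\diag(\beta_k)$ over it.
We put $\mu:=Q_{kk}|\alpha_k|$ on $I_k$ and $\mu:=0$ outside all the $I_k$.
Note that $Q_{kk}\preceq\gamma$ outside $I_k$.
At a point of the segment where $R_k<\sigma$, we have $m=R_k$ for that state, and $u_k^3\le6L_kA_{kk}\beta_k$.

By \eqref{F1}, \eqref{F2}, and \eqref{F3}, the $k$th column of $\p_aF$ differs from that of $A\diag(\beta_k)$ by $O(\delta^2A_{kk}u_k^2/m+1/(\e m))$.
With \eqref{gam} we get
\begin{equation}\label{alpha}
\dot\alpha=Q\alpha+e,\qquad|e|\preceq\delta^2(\mu+\gamma|\alpha|)+\e\gamma|\eta|_0.
\end{equation}

In the equation for $\eta_k$, the main term gives the damping $-u_k^3|\cL\eta_k|_0$, averaged over the segment.
The variation of $u_k^3$ contributes $O(u_k^3|\alpha_k|)$.
The damping absorbs the terms $\delta u_k^3|\eta_k^\perp|_3$ in \eqref{N2}, and for $R_k<\sigma$ also the terms $\delta u_k^2|\eta_k^\perp|_1/m$.
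For $R_k\ge\sigma$, interpolation gives
\[
O\Big(\delta\frac{u_k^2}m\Big)|\eta_k^\perp|_1\le\frac12u_k^3|\cL\eta_k|_0+O\big(\delta^{3/2}(u_k/m)^{3/2}\big)|\eta_k|_0,
\]
which we apply after summing \eqref{N2} over $j$.
Altogether,
\begin{equation}\label{eta}
\frac{\rd}{\rd t}|\eta|_0\preceq\delta\gamma|\eta|_0+\gamma|\alpha|+L\mu,\qquad\eta(0)=0.
\end{equation}
At an extinction, $|\eta|_0$ can only drop.\medskip

\noindent{\em Step 3.}
On $I_k$, equation \eqref{alpha} implies
\[
\frac{\rd}{\rd t}|\alpha_k|\ge\frac\mu2-O(\gamma)(X+\e LZ).
\]
We integrate this inequality, once as it stands and once after multiplication by the increasing function $L$.
By Step~1, an interval $I_k$ which ends with an extinction contributes no boundary term.
Using \eqref{ints}, we obtain for all $t'\le t$ that
\[
\int_0^{t'}\mu\preceq X+\e Z\qquad\text{and}\qquad\int_0^{t'}L\mu\preceq L(t')X+\e Z.
\]
Now \eqref{eta} gives $|\eta(t')|_0\preceq L(t')X+\delta Z$, and therefore $Z\preceq X$.
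It follows that $\int_0^t|e|\preceq\delta^2X$.
Since $|\alpha|$ is continuous across the extinctions, \eqref{contr} yields $X\le|\alpha(t)|+O(\delta^2)X$.
Both claims follow.
\end{proof}

\subsection{A Liouville inequality}\label{Sec:3.3}
For $t<T^*$ we record the set of surviving particles, the past extinction times, and the present areas,
\[
y(t):=\big(S(t),(\tau_j)_{j\notin S(t)},a(t)\big)\in Y_t:=\bigsqcup_{|S|\ge2}[0,t]^{S^c}\times\cO_S.
\]
We equip $Y_t$ with the measure $\rd\mathfrak m:=w_S(a)\,\rd\tau\,\rd a$ and set
\[
\Lambda(t):=\int_0^t\cD(a(t'))\,\rd t'.
\]
At most one particle is dying, so $\cD\preceq\gamma$ and $\Lambda\preceq1$.

\begin{prop}\label{P:Li}
For every $t$ and every Borel function $\varphi\ge0$ on $Y_t$,
\[
\int_{\{t<T^*\}}\varphi(y(t))\,e^{\Lambda(t)}\,w(a(0))\,\rd a(0)\le2\int_{Y_t}\varphi\,\rd\mathfrak m.
\]
\end{prop}
\begin{proof}
\noindent{\em Step 1.}
Along a solution, \eqref{F2} and Lemma~\ref{L:D}~(ii) give
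\[
\tr\p_aF+\frac{\rd}{\rd t}\log w=\sum_ju_j^2\big[(\hat A_{jj}u_j+F_j)+(\hat A_{jj}-A_{jj})F_j\big]+O(\e\gamma).
\]
By \eqref{F1}, the first bracket equals $\sum_{k\ne j}(|A_{jk}|+O(\delta^2))u_k+O(1)$.
Its total contribution is $\cD+O(\delta^2\gamma)$.
The second bracket contributes $O(\delta^2\gamma)$ for a particle which is not dying.
For a dying one it contributes $O(\delta^2\dot L_j/L_j^2)$, since $\dot L_j=-u_j^2F_j>0$.
We define, with a sufficiently large absolute exponent $\mathsf c$,
\[
\cE(t):=M^{\mathsf c}\delta^2\int_0^t\Big(L\gamma+\sum_{j\ \rm dying}\frac{\dot L_j}{L_j^2}\Big)\rd t'.
\]
By \eqref{ints} we have $\cE\le\log2$.
Let $\nu_t$ be the measure $e^{\Lambda(t)-\cE(t)}w(a(0))\,\rd a(0)$ on $\{t<T^*\}$.

We fix a list of $i$ labels and consider only those solutions in which these particles are the first to vanish, in this order.
Let $\tau=(\tau^1<\dots<\tau^i)$ be their extinction times, with $\tau^0:=0$, and let $S$ be the set of the remaining labels.
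We prove by induction on $i$ that $w_S\,\rd\tau\,\rd a$ dominates the following two measures.
\begin{itemize}
\item[(a$_i$)] The image under $a(0)\mapsto(\tau,a(\tau^i))$ of the measure $\nu_{\tau^i}$, whose weight is evaluated at the time $\tau^i$ of each solution.
\item[(b$_i$)] For each $t$, the image under $a(0)\mapsto(\tau,a(t))$ of $\nu_t$, restricted to the solutions with exactly $i$ extinctions in $[0,t]$.
\end{itemize}
Different lists correspond to disjoint parts of $Y_t$, so the bounds (b$_i$) imply the proposition.
The bound (a$_0$) is trivial.\medskip

\noindent{\em Step 2.}
We show that (a$_i$) implies (b$_i$).
Fix $\tau$ and consider the solutions with these extinction times and no others up to time $t$.
By Proposition~\ref{P:back}, at each time $t'\in[\tau^i,t]$ the vector $a(t')$ determines the solution within this family.
Moreover $\omega(t')$ is a locally Lipschitz function of $a(t')$, with constant $O(L)$.
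Thus the areas solve a closed equation $\dot a=\mathsf F(t',a)$ on the set which they sweep out.

We split the family into countably many parts, in each of which the curves $a(\cdot)$ are uniformly close and $m$ is bounded below.
On each part we extend $\mathsf F(t',\cdot)$ to a Lipschitz field on $\R^S$, by McShane's formula, and apply Liouville's formula to its flow.
At a density point of the swept set, the derivative of the extension is determined by $\mathsf F$.
So for almost every curve and almost every time, \eqref{F2} gives $\dv\mathsf F=\tr\p_aF+O(\e L\gamma)$.
By Step~1 the injective map $a(\tau^i)\mapsto a(t)$ therefore multiplies the measure $w_S\,\rd a$ at least by the exponential of the increment of $\Lambda-\cE$.
Integration in $\tau$ proves (b$_i$).\medskip

\noindent{\em Step 3.}
We show that (b$_i$) implies (a$_{i+1}$).
Let $j$ be the next label, let $a'$ denote the areas of the other particles, and let $\varphi(\tau,t,a')\ge0$ be continuous with compact support.
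By \eqref{dying} we have $-\dot R_j/(A_{jj}u_j^2)\to1$ as $R_j\to0$.
Hence the value of $\varphi\,e^{\Lambda-\cE}$ at the time $\tau^{i+1}$ equals
\[
\lim_{\rho\to0}\frac1\rho\int1_{\{0<R_j(t)<\rho\}}\,\varphi(\tau,t,a'(t))\,e^{\Lambda(t)-\cE(t)}A_{jj}u_j^2\,\rd t.
\]
We integrate against $w(a(0))\,\rd a(0)$ and use Fatou's lemma and (b$_i$).
Since $w_SA_{jj}u_j^2\,\rd a_j=w_{S\setminus\{j\}}\,\rd R_j$, the result is at most $\int\varphi\,w_{S\setminus\{j\}}\,\rd\tau\,\rd t\,\rd a'$.
This is (a$_{i+1}$).
\end{proof}

From now on the radii are random as in Theorem~\ref{MT1}.
The density of $a(0)$ is $\mathsf p(a)=\prod_j\e^{-2}\varpi(a_j/\e^2)$, where $\varpi$ is a probability density of bounded variation supported in $[1/2,2]$.

\begin{lemma}\label{L:cl}
The probability that the solution is stopped by a cluster is at most $r_*$.
\end{lemma}
\begin{proof}
By \eqref{wbound} we have $\mathsf p/w\le\e^{-4N}$ at time zero.
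Proposition~\ref{P:Li} and \eqref{wbound} then show, for $t\le1$ and $\rho\le\e$, that
\[
\mathbb P\big(t<T^*\text{ and two particles present at time $t$ have radii at most $\rho$}\big)\le\e^{-5N}\rho^5.
\]
By \eqref{F3} and \eqref{occ}, the areas change by at most $O(r_*^2+r_*\cJ(r_*))=O(r_*^2)$ in any time interval of length $r_*^3$.
If a cluster occurs, the above event thus holds with $\rho=M^{\mathsf c}r_*$ for all $t\in[T^*-r_*^3,T^*)$.
Integrating in $t$, we bound the probability of a cluster by $r_*^{-3}\e^{-5N}(M^{\mathsf c}r_*)^5$.
This is at most $r_*$, because $\e^{-5N}\le e^{5pM\log M}$.
\end{proof}

\subsection{The monotonicity property}\label{Sec:3.4}
By Proposition~\ref{P:Li}, the law of $y(t)$ has density at most $2(\mathsf p/w)(a(0))e^{-\Lambda(t)}$ with respect to $\mathfrak m$.
We now bound this density independently of the present areas.
The loss depends on the number of survivors, and it is not exponential in $N$.
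The reason is that adding mass to the survivors increases all earlier areas and so decreases $\Lambda$.

\begin{prop}\label{P:mon}
Let $t\le M^2\e^3$, $1\le n<N$, and $\zeta:=\e^2n/N$.
There are functions $f_S\ge0$ on $[0,t]^{S^c}$ with $\sum_S\int f_S\,\rd\tau\le e^{Cn}$ such that every solution with $t<T^*$ satisfies
\[
\frac{\mathsf p}w(a(0))\,e^{-\Lambda(t)}\le\lambda\Big(\frac C{\lambda\zeta^{3/2}}\Big)^{|S|}f_S(\tau),\qquad S=S(t),\quad\tau=(\tau_j)_{j\notin S}.
\]
\end{prop}
\begin{proof}
\noindent{\em Step 1.}
Set $r:=\e^{21/20}$.
Let $y=(S,\tau,b)\in Y_t$ have distinct times $\tau_j$ and radii larger than $r$.
We solve $\dot b=F^r(b)$ backward from time $t$, and at each time $\tau_j$ we insert the $j$th particle with radius $r$.
By Lemma~\ref{L:D}~(iv), the radii are larger than $r$ at all other times.
If they also stay below $M\e$, we define
\[
\Psi(y):=b(0)\qquad\text{and}\qquad\Lambda^r(y):=\int_0^t\cD(b)\,\rd t'.
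\]
The map $\Psi$ is injective, since $y$ is recovered by solving forward and removing each particle when its radius reaches $r$.
It is smooth as long as the order of the $\tau_j$ does not change.
Liouville's formula and the flux identity in Lemma~\ref{L:D}~(iv) give
\begin{equation}\label{jac}
w(\Psi(y))\,|\det D\Psi(y)|=e^{-\Lambda^r(y)}w_S(b).
\end{equation}

Let $\varpi_*(x):=\sup_{x'}\varpi(x')e^{-|x-x'|N/n}$, and let $\mathsf p_*$ be formed from $\varpi_*$ as $\mathsf p$ is from $\varpi$.
We have $\varpi_*\le\varpi+e^{-|\cdot|N/n}*|D\varpi|$, so $\int\varpi_*\le1+Cn/N$ and $\int\mathsf p_*\le e^{Cn}$.
We define
\[
f_S(\tau):=\int\frac{\mathsf p_*}w(\Psi(y))\,e^{-\Lambda^r(y)}w_S(b)\,\rd b,
\]
the integral being taken over the domain of $\Psi$.
By \eqref{jac}, $\sum_S\int f_S\,\rd\tau\le\int\mathsf p_*\le e^{Cn}$.\medskip

\noindent{\em Step 2.}
Consider a solution of \eqref{EP} with $y(t)=(S,\tau,a(t))$.
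Let $b$ be the backward solution with the same $S$ and $\tau$ and with $b(t)\in a(t)+[\zeta,2\zeta]^S$.
We argue on an interval $[t',t]$ on which its radii are at most $M\e/2$.

We have $F^r\le F^0$ componentwise, and $a_j=0<b_j$ at an insertion.
Hence \eqref{contr}, \eqref{F3}, and \eqref{ints} give
\[
|(a-b)^+|\le\int_0^t|F-F^0|\le\e'\qquad\text{for some $\e'\preceq\e^{5/2}$}.
\]
By Lemma~\ref{L:D}~(iii),
\[
\cD(b)\le\cD(b+\e'\one)+O(\e'r^{-5})\le\cD(a)+O(\e'r^{-5}).
\]
Since $t\e'r^{-5}\preceq\e^{1/4}$, it follows that
\begin{equation}\label{Lam}
\int_{t'}^t\cD(b)\le\Lambda(t)+1\preceq1.
\end{equation}
Furthermore $0\le-\sum_jF^r_j(b)\le rM\e\,\cD(b)$.
Counting also the inserted mass, we find
\[
|b-a|=\sum_j(b_j-a_j)+2|(a-b)^+|\le2\zeta|S|+O(r^2+r\e+\e')\le3\zeta|S|.
\]
In particular $|b|\le5N\e^2$, so the radii stay well below $M\e/2$.
By continuity we may take $t'=0$.

The bound $|b(0)-a(0)|\le3\zeta|S|$ implies $\mathsf p(a(0))\le e^{3|S|}\mathsf p_*(b(0))$.
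On the segment from $a(0)$ to $b(0)$ we have $|\p_j\log w|\le2\e^{-2}$, so $w(b(0))\le e^{6|S|}w(a(0))$.
Together with \eqref{Lam} this gives
\[
\frac{\mathsf p}w(a(0))\,e^{-\Lambda(t)}\le e^{10|S|}\frac{\mathsf p_*}w(b(0))\,e^{-\Lambda^r}.
\]
We multiply by $w_S(b(t))$ and integrate over the cube $a(t)+[\zeta,2\zeta]^S$.
On this cube $L_j\in[\lambda/2,2\lambda]$.
By \eqref{wbound} the integral of $w_S$ over it is at least $\lambda^{-1}(c\lambda\zeta^{3/2})^{|S|}$, and the claim follows.
\end{proof}

\subsection{The proof of the main result}\label{Sec:3.3b}\label{Sec:3.5}
It remains to show that a long-lived population of particles forces $\Lambda$ to be large, and to compare this gain with the loss in Proposition~\ref{P:mon}.

\begin{proof}[Proof of Theorem~\ref{MT1}]
\noindent{\em Step 1.}
Suppose that $k\ge2$ particles are present and that $m\ge\e^2$.
Then $1/(5\lambda)\le A_{jj}\le6/\lambda$ for all $j$.
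At most $k/120$ particles have $R_j^2>480N\e^2/k$.
The sum of $|A_{ij}|$ over all ordered pairs of distinct particles is $\sum A_{jj}\ge k/(5\lambda)$.
The pairs containing one of the large particles contribute at most $k/(10\lambda)$ to it.
Hence
\begin{equation}\label{Dlow}
\cD\ge\frac{c\,k}{\lambda\e^3}\Big(\frac kN\Big)^{3/2}.
\end{equation}

With a constant $K\ge1$ to be chosen, we set
\[
t_n:=K\lambda\e^3\Big(\frac Nn\Big)^{3/2}\log\frac{4N}n,\qquad1\le n<2N.
\]
For $n<N$ we have $t_{2n}\le t_n/2$, and $t_n<M^2\e^3$ if $\e$ is small.
We estimate the probability of the event
\[
B_n:=\{t_n<T^*,\ n(t_{2n})\le2n,\ n(t_n)>n\}.
\]
On this event, \eqref{Dlow} and the last bound in \eqref{ints} yield
\[
\Lambda(t_n)-\Lambda(t_{2n})\ge cKn\log(4N/n).
\]
We apply Proposition~\ref{P:mon} at time $t_{2n}$ and Proposition~\ref{P:Li} at time $t_n$.
With $S'$ and $S$ denoting the survivors at these two times, we get
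\[
\mathbb P(B_n)\le2\Big(\frac{4N}n\Big)^{-cKn}\sum_{|S'|\le2n}\lambda\Big(\frac C{\lambda\zeta^{3/2}}\Big)^{|S'|}\int f_{S'}\,\rd\tau\sum_{\substack{S\subset S'\\|S|>n}}t_n^{|S'|-|S|}\int_{|a|\le2N\e^2}w_S\,\rd a.
\]
In the last integral we insert the factor $\exp(|S|-|S||a|/(2N\e^2))\ge1$ and use \eqref{wbound}.
The integral then factorizes and is at most
\[
\lambda^{-1}\big(C\lambda\e^3(N/n)^{3/2}\big)^{|S|}\le\lambda^{-1}(Ct_n)^{|S|}.
\]
Since $t_n/(\lambda\zeta^{3/2})=K(N/n)^3\log(4N/n)$, we arrive at
\[
\mathbb P(B_n)\le\Big(\frac{4N}n\Big)^{-cKn}\Big(CK\Big(\frac{4N}n\Big)^4\Big)^{2n}.
\]
We fix $K$, depending only on $\varpi$ and $\vartheta$, so large that the right side is at most $(\vartheta/4)^n$ for all $n<N$.\medskip

\noindent{\em Step 2.}
By Step~1 and Lemma~\ref{L:cl}, with probability at least $1-\vartheta^{n_0}$ there is no cluster and none of the events $B_n$ with $n=2^in_0<N$ occurs.
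We assume this from now on.
If $T^*<M^2\e^3$, then one particle is left at $T^*$, and we put $n(t):=1$ for $t\ge T^*$.

For the largest of these numbers $n$, the condition $n(t_{2n})\le2n$ is trivial.
Descending induction therefore gives $n(t_n)\le n$ for all of them.
With Proposition~\ref{P:ex} this proves (i), and $T\le t_{n_0}$.

Let $t<T$ and $\bar R(t):=(N/n(t))^{1/2}$.
We choose $n=2^in_0$ with $n<n(t)\le2n$.
Then $t<t_n$, that is, $\hat t\le C\bar R^3\log(2\bar R)$.
This is the first inequality in \eqref{law}.
The second follows from $|\G(0)|\ge2\pi\e N$ and
\begin{equation}\label{per}
2\pi\sum R_j\le|\G(t)|\le7\sum R_j\le14\,\e N/\bar R(t).
\end{equation}

For the third, we note that the flux of $\nabla U$ through the circles $|z-x_j^0|=\rho$ with $2\delta^2<\rho<1/(2M)$ is $2\pi\dot a_j$.
Let $\|\cdot\|$ be the Euclidean norm on $\R^N$, where $a_j:=0$ after the extinction.
The Cauchy-Schwarz inequality on these disjoint annuli gives
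\[
-\frac{\rd}{\rd t}|\G(t)|=\int_{\R^2}|\nabla U|^2\ge\lambda\|\dot a\|^2.
\]
The length is continuous across the extinctions.
For $t'<t''<T$ we thus get from \eqref{per} that
\[
\|a(t'')-a(t')\|^2\le C\e^4N\,\frac{\hat t''-\hat t'}{\bar R(t')}.
\]
We sum over dyadic intervals and use the first inequality in \eqref{law}.
For $\hat t\ge2$ the result is
\[
\|a(t)\|\le C\e^2N^{1/2}\,\hat t^{\,1/3}(\log\hat t\,)^{1/6}.
\]
H\"older's inequality gives $N\e^2\le\sum R_j^2\le(\sum R_j)^{2/3}(2\|a\|)^{2/3}$.
Therefore
\[
|\G(t)|\ge c\,\e N\,\hat t^{\,-1/3}(\log\hat t\,)^{-1/6}.
\]
Since $|\G(0)|\le4\pi\e N$, the proof is complete.
\end{proof}

\appendix
\section{Properties of the integral operators and local solvability}\label{Appendix A}

We first prove the estimates used in Proposition~\ref{P:1}.

\begin{lemma}\label{L:A1}
The operators $\bK(h_j)$, $\bI_{ji}$, and $\bT_j$ extend holomorphically to the domain \eqref{dom}.
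For $1\le k\le4$ they satisfy
\begin{align*}
&|\bK(h_j)v|_k\le C|h_j|_k|v|_0,&&|\bK(h_j)1-h_j/2|_k\le C\delta|h_j|_k,\\[1ex]
&|\bI_{ji}v|_k\preceq\delta^2(1+|h_j|_k)|v|_0,&&|\bT_jv|_{k-1}\le C|h_j|_k|v|_0.
\end{align*}
Where $|h_j|_2<2\delta$, the same is true of $\mathsf k(h_j)$, with the estimate
\[
|\mathsf k(h_j)-1-(|D|^2-1)h_j|_k\le C\delta|h_j|_{k+2}.
\]
If $s_j=0$, then $\bK(h_j)v$ and $\mathsf k(h_j)-1$ have mean zero, the mean of $\bI_{ji}v$ is independent of $h_j$, and $\bI_{ij}v$ depends neither on $h_j$ nor on $v-v_0$.
If $s_i=s_j=0$, then $\bI_{ji}v$ has mean zero.
\end{lemma}
\begin{proof}
In terms of sequences, the product of two functions is
\[
(fg)_l=\sum_{l_1+l_2=l}s^{|l_1|+|l_2|-|l|}f_{l_1}g_{l_2}.
\]
The exponents are even and nonnegative.
So the product is holomorphic in $s^2$ for $|s^2|<1$, and $|fg|_k\le C(|f|_k|g|_0+|f|_0|g|_k)$, with $|fg|_0\le|f|_0|g|_0$.
For $s=0$ the mean is multiplicative.
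The claims for $\bT_j$, $\mathsf k$, and $\bI_{ji}$ follow by expanding in power series, since
\[
\mathsf k=\frac{\varrho^2+2\varrho'^2-\varrho\varrho''}{(\varrho^2+\varrho'^2)^{3/2}},\qquad\log\Big|\frac{z_j-z_i}{x_j-x_i}\Big|=\re\log\Big(1+\delta^2\frac{(\mathbf e\varrho_j)(\theta)-(\mathbf e\varrho_i)(\theta')}{x_j-x_i}\Big),
\]
and since $\mathbf e\varrho_j$ has mean zero for $s_j=0$.

Let $\phi:=\varrho_j-1$, so that $|\phi-h_j|_k\le C\delta|h_j|_k$.
The kernel of $2\pi\bK(h_j)$ is $\re\log(1+\Xi)$, where
\[
\Xi=\frac{e^{i\theta}\phi(\theta)-e^{i\theta'}\phi(\theta')}{e^{i\theta}-e^{i\theta'}}=\sum_l\phi_ls^{|l|}\sum_{q+q'=l}\epsilon_{qq'}e^{iq\theta+iq'\theta'}.
\]
Here $\epsilon_{qq'}$ is $1$ if $q,q'\ge0$, is $-1$ if $q,q'<0$, and is $0$ otherwise.
The inner sum has at most $1+|l|$ terms, and $|q|\le|l|$ in each.

We integrate $\Xi^n$ against $v$ and fix the frequencies $l_1,\ldots,l_n$ of the factors $\phi$ and the frequency $l_0$ of $v$.
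The integration forces $q_1'+\dots+q_n'=-l_0$.
The output frequency is thus $l=q_1+\dots+q_n=l_0+\dots+l_n$.
It satisfies $|l|\le n|l_{i_0}|$, where $l_{i_0}$ is the largest of $l_1,\ldots,l_n$ in modulus.
As an entry of a sequence, the term carries $s$ to the even nonnegative power $|l_0|+\dots+|l_n|-|l|$.
The constraint determines $q'_{i_0}$, so there are at most $\prod_{i\ne 0,i_0}(1+|l_i|)$ such terms.
Hence the contribution of $\Xi^n$, and likewise that of its conjugate, has $\bW_k$-norm at most $n^{k+1}|\phi|_k|\phi|_1^{n-1}|v|_0$.
Summation gives the first estimate and the holomorphy.
For $n=1$ and $v=1$ only the terms with $q'=0$ remain, and their real part is $(\phi+\phi_0)/2$.
This gives the second estimate.
For $s=0$ the mean involves only $l_0=\dots=l_n=0$, and then $\phi_0=0$.
\end{proof}

The last lemma provides the local solutions used in Proposition~\ref{P:ex}.

\begin{lemma}\label{L:A2}
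Consider an admissible state with $R_j\le M\e/2$, $|h_j|_3\le\delta/2$, and $|x_j-x_j^0|\le\delta^2/2$.
Then \eqref{EP} has an admissible solution starting from it, with $|h_j|_6$ integrable in time, on an interval which depends only on $\e$ and on a lower bound for $m$.
This solution defines a smooth solution to \eqref{PB1}, and smooth solutions to \eqref{PB1} are unique.
\end{lemma}
\begin{proof}
We project the initial state and $\cN_j$ onto the frequencies $|l|\le l_0$ and obtain ordinary differential equations.
The bounds \eqref{F3}, \eqref{N1}, and \eqref{shape} hold for their solutions.
These therefore remain admissible on a common interval, with $\int|h_j|_6\,\rd t$ and $|\dot\omega_j|_0$ bounded.
By compactness and interpolation, a subsequence converges uniformly in $\bW_2$ and in $L_1(\bW_5)$ as $l_0\to\infty$.
The limit solves \eqref{EP}.
Since $s_j<1/2$, the curves are analytic, and smoothness in time follows from the equation.

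Let two smooth solutions have the same initial interface.
Denote by $\chi_1,\chi_2$ the indicator functions of the inner phases, so that $\p_t\chi_i=\Delta U_i$.
For short times the second interface is a normal graph $\psi$ over the first.
The functions $U_i$ are Lipschitz continuous and equal the curvature on the respective interface.
Thus, with constants depending on the two solutions,
\[
\frac12\frac{\rd}{\rd t}\|\chi_1-\chi_2\|_{\dot H^{-1}}^2=-\int_{\R^2}(U_1-U_2)(\chi_1-\chi_2)\le-c'\|\psi'\|_{L_2}^2+C'\|\psi\|_{L_2}^2.
\]
Testing $\chi_1-\chi_2$ with functions which are constant along the normals near the interface, and interpolating, we bound the right side by $C''\|\chi_1-\chi_2\|_{\dot H^{-1}}^2$.
Gronwall's lemma gives uniqueness.
\end{proof}

By uniqueness and the same compactness argument, solutions depend continuously on their data between extinctions.
In particular, all quantities considered in Section~\ref{Sec:3} are Borel functions of $a(0)$.

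\end{document}
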